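\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\pt}{\partial_t}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\Ext}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jt}{\langle t\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Charged conductors in nonlinear electrodynamics]
{Global stability of charged conductors in nonlinear electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

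\begin{document}

\begin{abstract}
We prove small data global existence for the quasilinear Maxwell equations outside a strictly convex perfect conductor in $\R^3$, without conductivity or boundary damping. The result holds for smooth, lossless, isotropic and reflection invariant constitutive laws, including those of Kerr and Born--Infeld. The conductor may carry a small charge. Its electrostatic field is then asymptotically stable, and the perturbation scatters to a free electromagnetic wave. The proof couples weighted Sobolev estimates with a local energy estimate for an anisotropic Maxwell system with variable coefficients, obtained from a multiplier that vanishes on the boundary.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the global existence problem for the Maxwell equations
\begin{equation}\label{max}
\pt D=\curl H,\qquad \pt B=-\curl E,\qquad \dv D=\dv B=0
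\end{equation}
outside a perfect conductor, when $(D,B)$ is a nonlinear function of $(E,H)$ and no energy is dissipated.

In the whole space, small solutions are global for cubic perturbations of the vacuum law (see Racke \cite{Ra}). Liess \cite{Li} treated crystal optics with nonlinearities of higher order. For the Born--Infeld system, the stability of the zero field was proved by Speck \cite{Spe}, and by Pasqualotto \cite{Pa} on the Schwarzschild space-time. With a perfectly conducting boundary, the local theory is available from Spitz \cite{Sp}. Global solutions have been constructed on bounded domains with the help of dissipation: a conductivity in Lasiecka, Pokojovy and Schnaubelt \cite{LPS}, and an absorbing boundary condition in Pokojovy and Schnaubelt \cite{PS}.

For quasilinear wave equations, the conservative exterior problem has a long history. We refer to \cite{ST,KSS04,MS05,MS06} for the Dirichlet condition, and to Yuan \cite{Yu} and Hou, Yin and Yuan \cite{HYY} for the Neumann condition. These results do not cover \eqref{max}, for which the boundary is characteristic, the boundary condition mixes the Dirichlet and Robin types, and there are stationary solutions of finite energy. To our knowledge, global existence for \eqref{max} outside a conductor has remained open, even for an uncharged ball.

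We solve this problem for strictly convex conductors, and we allow a small charge. The strategy comes from Wang's work on the Glassey conjecture \cite{Wa}, which builds on Keel, Smith and Sogge \cite{KSS02} and Metcalfe and Sogge \cite{MS06}. A local energy estimate with variable coefficients supplies integrability in time, and weighted Sobolev estimates turn angular regularity into decay in space.

Two difficulties have to be overcome. First, the radial multiplier used in \cite{MS06,Wa} produces the boundary term $(x\cdot\nu)(|H|^2-|E|^2)$, which has no sign. We use instead a multiplier that vanishes on the conductor, and accept a loss of derivatives. Second, the charge makes the linearized medium inhomogeneous and anisotropic, and it creates quadratic terms. Because of the loss, the linearized medium cannot be treated as a perturbation of the vacuum after the fact. What saves the multiplier argument is that, on the conductor, the optic axis of this medium is the normal direction.

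We now describe the setting. Let $\mathcal K\subset\R^3$ be a compact convex body, with $0$ in its interior, whose boundary is smooth and has positive principal curvatures. Put $\Ext=\R^3\setminus\mathcal K$, $\rho(x)=\operatorname{dist}(x,\mathcal K)$ and $\nu=\nabla\rho$. We impose
\begin{equation}\label{bc}
\nu\times E=0,\qquad \nu\cdot B=0\qquad\text{on }\pa\Ext .
\end{equation}
With $U=(E,H)$, the constitutive law is
\begin{equation}\tag{H}\label{H}
(D,B)=\Theta(U)=\nabla_U\big[\psi(|E|^2,|H|^2,(E\cdot H)^2)\big],
\end{equation}
where $\psi(y_1,y_2,y_3)$ is smooth near $0$ and $\pa_1\psi(0)=\pa_2\psi(0)=1/2$. Thus $\Theta'$ is symmetric and $\Theta(U)=U+O(|U|^3)$. The Kerr and Born--Infeld laws correspond to
$$\psi=\tfrac12(y_1+y_2)+\tfrac{\kappa}{4}y_1^2,\qquad \psi=1-\sqrt{1-y_1-y_2+y_1y_2-y_3}.$$
We keep $U$ in a fixed ball about the origin on which $\frac12\le\Theta'\le2$.

The charge $q=\int_{\pa\Ext}\nu\cdot D$ is conserved. Each small $q$ is the charge of an electrostatic solution $U_q=(E_q,0)$, constructed in Lemma \ref{static}, and $U_0=0$. Smooth data $U^0$ are called \emph{compatible} if they satisfy the divergence constraints and \eqref{bc}, and if all the formal derivatives $\pt^kE(0)$ computed from \eqref{max} are normal to $\pa\Ext$ on the boundary. Examples are given by $\Theta(U^0)=\Theta(U_q)+(\curl v_1,\curl v_2)$ with small $v_1,v_2\in C_0^\infty(\Ext)$.

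Some notation is needed for the statements. We write $\jx=\sqrt{1+|x|^2}$, $\pa=(\pt,\nabla)$, and
$$|v|_k=\sum_{|a|\le k}|\pa^av|,\qquad \|v\|_{k,\sigma}=\sum_{|a|\le k}\|\jx^\sigma\nabla^av\|_{L^2(\Ext)} .$$
The rotations $\Omega=x\times\nabla$ and the scaling $S=t\pt+x\cdot\nabla$ act componentwise. Throughout, $s=3/5$, and $L^p_TL^r$ means $L^p([0,T];L^r(\Ext))$. The local energy norm is
$$\|v\|_{LE_k}=\||v|_k\|_{L^\infty_TL^2}+\|\jx^{-s}|v|_k\|_{L^2_TL^2}.$$
The constants implicit in $\les$ never depend on $T$, on small $q$, or on the support of the data.

Our first theorem gives global existence and asymptotic stability.

\begin{thm}\label{main}
Assume \eqref{H}. There are an integer $N$ and constants $q_0,\ep_0>0$, depending only on $\mathcal K$ and $\psi$, with the following property. Let $|q|\le q_0$, and let $U^0\in C^\infty(\overline\Ext)$ be compatible data such that $U^0-U_q$ has bounded support and
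$$\|U^0-U_q\|_{N,2}=\ep\le\ep_0 .$$
Then \eqref{max}, \eqref{bc} has a unique global solution $U\in C^\infty([0,\infty);H^\infty(\Ext))$ with $U(0)=U^0$. With $T=\infty$, the perturbation $V=U-U_q$ satisfies
\begin{gather}
\||V|_N\|_{L^\infty_TL^2}+\|V\|_{LE_{N-3}}\les\ep,\label{main1}\\
|V(t,x)|\les\ep\min\big(\jx^{-2/3},\jx^2\jt^{-1/2}\big)\les\ep\jt^{-1/8}.\label{main2}
\end{gather}
\end{thm}

The second theorem says that the perturbation is radiated away as a linear wave.

\begin{thm}\label{scat}
For the solution of Theorem \ref{main}, there is a divergence free, finite energy solution $V^+$ of the vacuum Maxwell equations in $\R^{1+3}$ such that
$$\lim_{t\to\infty}\|U(t)-U_q-V^+(t)\|_{L^2(\Ext)}=0 .$$
\end{thm}

\begin{rem}
We have not optimized the regularity or the decay rates. The proof works with $N=1994$.
\end{rem}

\begin{rem}
We do not treat nonconvex conductors or large charges. Some restriction on the charge is to be expected for a method based on local energy decay. For the Born--Infeld law outside a ball, the rays of the linearized system are the geodesics of $dr^2+(r^2+Q^2r^{-2})d\omega^2$, where $Q=q/4\pi$. If the radius of the ball is less than $|Q|^{1/2}$, an open set of reflected rays is trapped between the conductor and the sphere $r=|Q|^{1/2}$.
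\end{rem}

Section \ref{sec2} collects the Sobolev and elliptic estimates and constructs $U_q$. The local energy estimates are proved in Section \ref{sec3}. Theorems \ref{main} and \ref{scat} are proved in Sections \ref{sec4} and \ref{sec5}.

\section{Sobolev-type and elliptic estimates}\label{sec2}

We begin with a consequence of \cite[Lemma 2.2]{Wa} that uses only one rotation.

\begin{lem}\label{sob}
For every $\sigma\in\R$,
$$\|\jx^\sigma v\|_{L^\infty}\les\|v\|_{2,\sigma},\qquad
\|\jx^{\sigma+2/3}v\|_{L^\infty}\les\|v\|_{2,\sigma}+\|\Omega v\|_{1,\sigma}.$$
\end{lem}
\begin{proof}
The first bound is the local Sobolev embedding. For the second, use $H^1\subset L^6$ on $[j,j+1]\times\mathbb S^2$ for large $j$. The volume element $r^2dr\,d\omega$ contributes the factor $j^{1/3}j^{-1}$. Together with the usual embedding near $\mathcal K$, this gives
$$\|\jx^{\sigma+2/3}v\|_{L^6}\les\|v\|_{1,\sigma}+\|\Omega v\|_{0,\sigma}.$$
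Apply this to $v$ and $\nabla v$, and use the local embedding $W^{1,6}\subset L^\infty$.
\end{proof}

Next we construct the electrostatic field.

\begin{lem}\label{static}
For small $q$ there is a smooth stationary solution $U_q=(E_q,0)$ of \eqref{max}, \eqref{bc} with charge $q$, such that $|\nabla^aE_q|\le C_a|q|\jx^{-2-|a|}$ for all $a$. The matrix $A_0=\Theta'(U_q)$ has the block form $\operatorname{diag}(\gamma_e,\gamma_h)$. With $\delta=q^2$, it satisfies
\begin{gather}
|\nabla^a(A_0-I)|\le C_a\delta\jx^{-4-|a|},\tag{A1}\label{A1}\\
\gamma_e,\gamma_h\in\operatorname{span}\{I,\nu\otimes\nu\}\quad\text{at each point of }\pa\Ext.\tag{A2}\label{A2}
\end{gather}
\end{lem}
\begin{proof}
We have $\Theta(E,0)=(E+n(E),0)$ with $n(E)=O(|E|^3)$. We seek $E_q=\nabla\phi$, where
$$\Delta\phi=-\dv n(\nabla\phi),\qquad \phi|_{\pa\Ext}=c,\qquad\phi(\infty)=0 .$$
Let $C^{k}_{\beta}$ denote the weighted H\"older space of order $k+\frac12$, with $|\nabla^jv|\les\jx^{-\beta-j}$ and the corresponding scaled seminorm. The Dirichlet Green operator maps $C^0_4$ to $C^2_1$. This follows from $\int|x-y|^{-1}\langle y\rangle^{-4}dy\les\jx^{-1}$ and the Schauder estimates on dyadic annuli. The map $\phi\mapsto\dv n(\nabla\phi)$ sends $C^2_1$ to $C^0_4$ and vanishes to third order at $0$.

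The implicit function theorem therefore gives $\phi=c\phi_0+O(c^3)$ for small $c$, where $\phi_0$ is the capacitary potential. The charge is $c\int_{\pa\Ext}\pa_\nu\phi_0+O(c^3)$ and the integral is nonzero, so we can solve for $c=O(q)$. The higher derivatives are bounded by repeating the Schauder estimates.

At $H=0$, \eqref{H} gives a block diagonal $\Theta'$ with
$$\gamma_e=2\pa_1\psi\,I+4\pa_1^2\psi\,E_q\otimes E_q,\qquad \gamma_h=2\pa_2\psi\,I+2\pa_3\psi\,E_q\otimes E_q.$$
This proves \eqref{A1}. It also proves \eqref{A2}, because $E_q$ is normal to $\pa\Ext$.
\end{proof}

Write $V=(e,h)$ and $\LL V=(\curl h,-\curl e)$. The operator $\LL$ is skew-adjoint on $L^2(\Ext)$, with domain
$$\mathcal D=\{V\in L^2:\ \LL V\in L^2,\ \nu\times e|_{\pa\Ext}=0\}.$$
We call $P=(P^e,P^h)$ \emph{neutral} if
$$\dv P^e=\dv P^h=0,\qquad \nu\cdot P^h|_{\pa\Ext}=0,\qquad\int_{\pa\Ext}\nu\cdot P^e=0 .$$
If $V\in\mathcal D$, then $\LL V$ is neutral. A \emph{Maxwell pair} $(V,P)$ consists of smooth fields on $[0,T]\times\overline\Ext$, with bounded support, such that
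$$\pt P=\LL V,\qquad \nu\times e|_{\pa\Ext}=0,\qquad P(t)\text{ is neutral for each }t.$$

We use the following regularity theorem for the div-curl system (Weber \cite{We} near the boundary, and interior regularity elsewhere). Let $\gamma$ be $I$, $\gamma_e$ or $\gamma_h$, let $j\ge1$, and suppose that either $\nu\times v=0$ or $\nu\cdot\gamma v=0$ on $\pa\Ext$. Then
\begin{equation}\label{divcurl}
\|v\|_{j,\sigma}\les\|v\|_{0,\sigma}+\|\curl v\|_{j-1,\sigma}+\|\dv(\gamma v)\|_{j-1,\sigma},
\end{equation}
and the left side is finite whenever the right side is. The weights are inserted by applying the unweighted result to $\jx^\sigma v$ and inducting on $j$. For $j\le N$, the constant is uniform in small $\delta$, by perturbation from $\gamma=I$.

\begin{lem}\label{ell}
If $\nu\times e=0$ on $\pa\Ext$ and $A_0V+G$ is neutral, then
\begin{equation}\label{ell1}
\|V\|_{j,\sigma}\les\|V\|_{0,\sigma}+\|\LL V\|_{j-1,\sigma}+\|G\|_{j,\sigma}.
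\end{equation}
If $(V,P)$ is a Maxwell pair and $G=P-A_0V$, then at each time
\begin{equation}\label{ell2}
\|\jx^\sigma|V|_k\|_{L^2}\les\sum_{j\le k}\|\pt^jV\|_{0,\sigma}+\|\jx^\sigma|G|_k\|_{L^2}.
\end{equation}
\end{lem}
\begin{proof}
For \eqref{ell1}, apply \eqref{divcurl} to $e$ and to $h+\gamma_h^{-1}G^h$. For \eqref{ell2}, note that $\pt^jP$ is neutral and $\LL\pt^jV=A_0\pt^{j+1}V+\pt^{j+1}G$. Apply \eqref{ell1} to $\pt^jV$ and induct on the number of spatial derivatives.
\end{proof}

\section{Local energy estimates}\label{sec3}

We first study the stationary problem
\begin{equation}\label{res}
z(A_0V+G)=\LL V+J,\qquad V\in\mathcal D,\qquad 0<\re z\le1,
\end{equation}
where $J$ is neutral and
$$\Ss:=\|G\|_{1,s}+\|J\|_{1,s}<\infty .$$
Note that $A_0V+G$ is then neutral. As is customary (see e.g.\ \cite{MST}), we treat high frequencies by a positive commutator and bounded frequencies by compactness.

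\subsection{High frequencies}
Multipliers built from convex functions go back to Morawetz \cite{Mo}. The way we absorb lower order terms into a degenerate estimate is similar to the treatment of degenerate trapping by Christianson and Wunsch \cite{CW}.

\begin{lem}\label{high}
There are $\lambda_0,\delta_1>0$ such that, if $\delta\le\delta_1$, $|z|\ge\lambda_0$ and $G\in H^2(\Ext)$, then solutions of \eqref{res} satisfy $\|V\|_{0,-s}\les|z|^2\Ss$.
\end{lem}
\begin{proof}
Two applications of \eqref{ell1} show that $V\in H^2$. Put $\lambda=|z|\ge 3$, $\eta=\re z$ and $\alpha=\gamma_h^{-1}$. The second half of \eqref{res} reads
\begin{equation}\label{hh}
zh=-\alpha(\curl e+zG^h-J^h).
\end{equation}
Eliminating $h$, we get
\begin{equation}\label{ee}
z^2\gamma_ee+\curl(\alpha\curl e)=F,\qquad\dv(\gamma_ee)=g,
\end{equation}
where $F=zJ^e-z^2G^e-\curl\big(\alpha(zG^h-J^h)\big)$ and $g=-\dv G^e$. Hence
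$$\Ff:=\|F\|_{0,s}+\|g\|_{0,s}\les\lambda^2\Ss.$$

Define
$$w=(1+\rho)^{-2s},\qquad f=1-(1+\rho)^{1-2s},\qquad X=f\nu .$$
Then $w\approx\jx^{-2s}$, $f\approx\min(\rho,1)$ and $f'=(2s-1)w$. With $\pa_\nu=\nu\cdot\nabla$, set
$$\mathcal I=\int w|e|^2,\qquad \Bb=\int w\big(|\pa_\nu e|^2+f|\nabla e|^2\big),\qquad\Rr=\lambda \mathcal I+\lambda\Ff^2 .$$

{\em Lower order terms:}
Testing \eqref{ee} with $\omega\bar e$, for a real weight $\omega$, gives
\begin{equation}\label{lag}
z^2\!\int\omega\gamma_ee\cdot\bar e+\int\omega\,\alpha\curl e\cdot\curl\bar e+\int\alpha\curl e\cdot(\nabla\omega\times\bar e)=\int\omega F\cdot\bar e .
\end{equation}
Taking $\omega=w$ and using \eqref{divcurl}, we find
\begin{equation}\label{h1}
\|e\|_{1,-s}^2\les\lambda^2\mathcal I+\Ff^2 .
\end{equation}
For $\omega=1$, the imaginary part of \eqref{lag} gives $\eta\lambda\|e\|_{L^2}^2\les\Ff \mathcal I^{1/2}$. The real part and \eqref{divcurl} give $\|e\|_{H^1}^2\les\lambda^2\|e\|_{L^2}^2+\Ff \mathcal I^{1/2}+\Ff^2$. These bounds, \eqref{h1} and the trace inequality imply
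\begin{equation}\label{lot}
\eta\lambda\|e\|_{L^2}\|e\|_{H^1}+\int w|e|(|e|+|\nabla e|)+\int_{\pa\Ext}|e|^2+\Ff\|e\|_{1,-s}\les\Rr .
\end{equation}
Finally take $\omega=wf$. Since $|\nabla\omega|\les w$ and $-\re z^2\ge\lambda^2/2$, the real part of \eqref{lag} yields
\begin{equation}\label{kin}
\lambda^2\int wf|e|^2\les\Bb+\Rr .
\end{equation}

{\em The commutator:}
The Hessian $\nabla^2\rho$ annihilates $\nu$. On $\nu^\perp$ its eigenvalues are $\kappa_i/(1+\kappa_i\rho)\approx\jx^{-1}$, where $\kappa_i>0$ are the principal curvatures at the nearest boundary point. Also $|\nabla^3\rho|\les\jx^{-2}$. Since $\nabla X=f'\nu\otimes\nu+f\nabla^2\rho$, it follows that
\begin{equation}\label{pos}
\pa_iX^k\,\xi_i\bar\xi_k\gtrsim w\big(|\nu\cdot\xi|^2+f|\xi|^2\big),\qquad|\nabla^2X|\les w .
\end{equation}
Here and below, repeated indices are summed.

Let $M=X\cdot\nabla+\frac12\dv X$. As $X=0$ on $\pa\Ext$, we have $\nu\times Me=0$ there. For the same reason, for $v\in H^1$ and $\gamma\in\{\gamma_e,\alpha\}$,
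\begin{equation}\label{skew}
\re\int\gamma v\cdot M\bar v=-\frac12\int(X\cdot\nabla\gamma)v\cdot\bar v=O\Big(\delta\int wf|v|^2\Big).
\end{equation}
Testing \eqref{ee} with $M\bar e$ produces no boundary term:
$$z^2\int\gamma_ee\cdot M\bar e+\int\alpha\curl e\cdot\curl M\bar e=\int F\cdot M\bar e .$$
The right side is $O(\Rr)$. The real part of the first term is $O(\delta\Bb+\Rr)$, by \eqref{skew}, \eqref{kin}, \eqref{lot} and $|\operatorname{Im}z^2|\le2\eta\lambda$. Moreover,
$$\curl Me=M\curl e+\mathcal C+\tfrac12\nabla(\dv X)\times e,\qquad\mathcal C=\nabla X^k\times\pa_ke .$$
Using \eqref{skew} with $v=\curl e$, and \eqref{lot} again, we arrive at
\begin{equation}\label{comm}
\re\int\alpha\curl e\cdot\overline{\mathcal C}=O(\delta\Bb+\Rr).
\end{equation}

{\em Use of the boundary structure:}
For $\gamma\in\{\gamma_e,\alpha\}$, write
$$\gamma=\gamma^0I+\gamma^1\nu\otimes\nu+\gamma^\sharp,\qquad \gamma^0=\tfrac12(\operatorname{tr}\gamma-\gamma\nu\cdot\nu),\qquad\gamma^1=\gamma\nu\cdot\nu-\gamma^0 .$$
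By \eqref{A1}, the functions $\gamma^0-1$, $\gamma^1$, $\gamma^\sharp$ and their gradients are $O(\delta w)$. By \eqref{A2}, $\gamma^\sharp$ vanishes on $\pa\Ext$, so $|\gamma^\sharp|\les\delta wf$. This has two consequences.

First, $\mathcal C=f'\nu\times\pa_\nu e+O(f|\nabla e|)$, so that $|\nu\cdot\mathcal C|\les f|\nabla e|$. Therefore $\alpha$ may be replaced by the scalar $\alpha^0$ in \eqref{comm}. Second, the constraint $\dv(\gamma_ee)=g$ gives
\begin{equation}\label{dive}
|\dv e|\les|g|+w|e|+\delta w\big(|\pa_\nu e|+f|\nabla e|\big).
\end{equation}

Now
$$\curl e\cdot\overline{\mathcal C}=\pa_iX^k\,\pa_ie_j\,\pa_k\bar e_j-\pa_jX^k\,\pa_ie_j\,\pa_k\bar e_i .$$
By \eqref{pos}, the first term dominates the integrand of $\Bb$. For the second we use the identity
$$\pa_ie_j\,\pa_k\bar e_i=\pa_ke_j\dv\bar e+\pa_i(e_j\pa_k\bar e_i)-\pa_k(e_j\dv\bar e).$$
Since $|\pa_jX^k\pa_ke_j|\les|\pa_\nu e|+f|\nabla e|$, \eqref{dive} and \eqref{lot} show that
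$$\int\alpha^0\pa_jX^k\pa_ke_j\dv\bar e=O(\delta\Bb+\Rr).$$
We integrate the other two terms by parts. The interior contribution is $O(\int w|e||\nabla e|)=O(\Rr)$. On $\pa\Ext$ we have $\pa_jX^k=f'(0)\nu_j\nu_k$, so the boundary contribution is
$$f'(0)\int_{\pa\Ext}\alpha^0(\nu\cdot e)\big(\dv\bar e-\nu\cdot\pa_\nu\bar e\big).$$
The last factor is the tangential divergence of $\bar e$. Since $e=(\nu\cdot e)\nu$ on $\pa\Ext$, it equals $(\nu\cdot\bar e)\dv\nu$. The boundary contribution is thus $O(\Rr)$ by \eqref{lot}.

We have shown that $\Bb\les\delta\Bb+\Rr$. Fixing $\delta_1$ small, we obtain $\Bb\les\Rr$.

{\em Removal of the degeneracy:}
For $0<\beta\le1/2$, integration along the normal lines gives
$$\int_{\rho\le\beta}|e|^2\les\beta^2\int_{\rho\le2\beta}|\pa_\nu e|^2+\int_{\beta\le\rho\le2\beta}|e|^2 .$$
Since $f\gtrsim\beta$ for $\rho\ge\beta$, we deduce from \eqref{kin} that
$$\mathcal I\les\beta^2\Bb+\beta^{-1}\int wf|e|^2\les(\beta^2+\beta^{-1}\lambda^{-2})\Rr .$$
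The choice $\beta=\lambda^{-2/3}$ gives $\mathcal I\les\lambda^{-1/3}(\mathcal I+\Ff^2)$. Hence $\mathcal I\les\Ff^2$ for $\lambda\ge\lambda_0$, with $\lambda_0$ independent of $\delta\le\delta_1$. The bound for $h$ follows from \eqref{hh} and \eqref{h1}.
\end{proof}

\subsection{Bounded frequencies}
From now on, $\chi$ is a fixed smooth function that vanishes near $\mathcal K$ and equals $1$ for large $|x|$. Let $R_0(z)=(z^2-\Delta)^{-1}$ on $\R^3$, with kernel $e^{-z|x-y|}/(4\pi|x-y|)$. The stationary form of the free local energy estimate (the flat case of \cite[Lemma 3.1]{Wa}; see also \cite{PV}) is
\begin{equation}\label{free}
\|\jx^{-s}(z,\nabla)R_0(z)v\|_{L^2(\R^3)}\les\|\jx^sv\|_{L^2(\R^3)},\qquad\re z>0 .
\end{equation}
If $v$ is supported in a fixed ball, the kernel shows that also $\|\jx^{-s}R_0(z)v\|_{L^2}\les\|v\|_{L^2}$.

\begin{lem}\label{low}
If $\delta$ is small enough and $|z|\le\lambda_0$, then solutions of \eqref{res} satisfy $\|V\|_{1,-s}\les\Ss$.
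\end{lem}
\begin{proof}
By \eqref{ell1}, $V\in H^1$. Since $\|(A_0-I)V\|_{1,s}\les\delta\|V\|_{1,-s}$, we may move this term into $G$ and absorb it. It therefore suffices to treat $A_0=I$.

In that case $\dv V=-\dv G$. As $\LL^2=\Delta-\nabla\dv$, we get
$$(z^2-\Delta)V=\nabla\dv G+(z+\LL)(J-zG).$$
Multiply by $\chi$, commute $\chi$ past the outer derivatives, and invert $z^2-\Delta$. The free estimates give
\begin{equation}\label{rep}
\chi V=-R_0(z)[\Delta,\chi]V+V',\qquad\|V'\|_{0,-s}\les\Ss .
\end{equation}
We write $[\Delta,\chi]V=2\pa_j(V\pa_j\chi)-V\Delta\chi$, and use the free estimates once more, together with \eqref{ell1}. For a fixed $R$ this gives
\begin{equation}\label{fred}
\|V\|_{1,-s}\les\|V\|_{L^2(\Ext\cap\{|x|<R\})}+\Ss .
\end{equation}

Suppose the lemma fails. Then there are solutions with $\|V_n\|_{1,-s}=1$, $\Ss_n\to0$ and $z_n\to z_*$. A subsequence converges weakly in $H^1_{loc}(\overline\Ext)$ and strongly in $L^2_{loc}(\overline\Ext)$ to some $V_*=(e_*,h_*)$. By \eqref{fred}, $V_*\ne0$. The limit is neutral and satisfies $z_*V_*=\LL V_*$ and $\nu\times e_*=0$. It is smooth up to the boundary by \eqref{divcurl}. Passing to the limit in \eqref{rep}, we find
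$$\chi V_*=-R_0(z_*)[\Delta,\chi]V_*,$$
where $R_0(z_*)$ is defined by its kernel. There are three cases.

If $\re z_*>0$, then $V_*\in\mathcal D$, and $V_*=0$ because $\LL$ is skew-adjoint.

If $z_*=-ik$ with $k$ real and nonzero, we may assume $k>0$ after complex conjugation. Then $V_*$ is a time-harmonic Maxwell field whose Cartesian components satisfy the Sommerfeld condition, and $\nu\times e_*=0$ on $\pa\Ext$. Such a field vanishes, by the uniqueness theorem for scattering by a perfect conductor \cite[Chapter 6]{CK}.

If $z_*=0$, then $V_*$ is curl free and divergence free, and $V_*=O(|x|^{-1})$. As $\Ext$ is simply connected, $e_*=\nabla\phi_1$ and $h_*=\nabla\phi_2$ with $\phi_j$ harmonic. By the expansion in spherical harmonics, we may take $\phi_j=O(|x|^{-1})$, and then $\nabla\phi_j=O(|x|^{-2})$. On $\pa\Ext$, the function $\phi_1$ is constant and has zero flux, while $\pa_\nu\phi_2=0$. Green's formula gives $V_*=0$.

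Each case contradicts $V_*\ne0$.
\end{proof}

\subsection{Higher order estimates}
We fix $q_0$ so that all the preceding lemmas apply for $|q|\le q_0$.

\begin{lem}[Local energy estimate]\label{LE}
Let $(V,P)$ be a Maxwell pair on $[0,T]$, $T\ge1$, and put $G=P-A_0V$. Then, for $k\le N$,
$$\|V\|_{LE_k}\les\|\jx^s|V|_{k+3}\|_{L^2_1L^2}+\|\jx^s|G|_{k+3}\|_{L^2_TL^2}.$$
\end{lem}
\begin{proof}
Call the right side $\mathcal M$. Let $\zeta(t)$ be smooth, with $\zeta=0$ for $t\le1/4$ and $\zeta=1$ for $t\ge1/2$. The fields $\tilde V=\zeta V$ and $\tilde G=\zeta G$ satisfy
\begin{equation}\label{cut}
\pt(A_0\tilde V+\tilde G)=\LL\tilde V+J,
\end{equation}
where $J=\zeta'P$ is neutral. Extend $\tilde G$ beyond $t=T$ by a higher order reflection and a cutoff, so that
$$\|\jx^s(|\tilde G|_{k+3}+|J|_{k+3})\|_{L^2(\R\times\Ext)}\les\mathcal M .$$
Extend $\tilde V$ as the solution of \eqref{cut}. This is possible because $A_0^{-1}\LL$ is skew-adjoint for the inner product weighted by $A_0$.

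The Laplace transform of \eqref{cut} is \eqref{res}. We apply Lemmas \ref{high} and \ref{low} and Plancherel's theorem on the line $\re z=\eta$, and let $\eta\to0$. This gives
$$\|\jx^{-s}\pt^j\tilde V\|_{L^2(\R\times\Ext)}\les\mathcal M,\qquad j\le k .$$
The energy identity
$$\frac{d}{dt}\int A_0\pt^j\tilde V\cdot\pt^j\tilde V=2\int\pt^j(J-\pt\tilde G)\cdot\pt^j\tilde V$$
then gives $\|\pt^j\tilde V\|_{L^\infty_TL^2}\les\mathcal M$.

Sobolev's inequality in time bounds $\||V|_k\|_{L^\infty_1L^2}$ and $\||G|_k\|_{L^\infty_TL^2}$ by a multiple of $\mathcal M$. The spatial derivatives of $V$ are now recovered from \eqref{ell2}, with $\sigma=0$ and $\sigma=-s$.
\end{proof}

To commute with $\Omega$ and $S$ we use Lie derivatives, as in \cite{ChK}, so that the constraints are preserved exactly.

\begin{lem}\label{LEZ}
In the situation of Lemma \ref{LE}, let $Z$ be $S$ or a component of $\Omega$. Then
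$$\|ZV\|_{LE_k}\les\|\jx^2|V|_{k+4}\|_{L^2_1L^2}+\|V\|_{LE_{k+3}}+\|\jx^s(|ZG|_{k+3}+|G|_{k+4})\|_{L^2_TL^2}.$$
\end{lem}
\begin{proof}
For a vector field $K(x)$ vanishing near $\pa\Ext$, set
$$(\ell_Kv)_i=K\cdot\nabla v_i+v_j\pa_iK^j,\qquad\ell'_Kv=K\cdot\nabla v-v\cdot\nabla K+(\dv K)v .$$
Then $\curl\ell_Kv=\ell'_K\curl v$ and $\dv\ell_K'v=\dv(K\dv v)$. Hence $(\ell_KV,\ell'_KP)$ is a Maxwell pair. So is $(t\pt V+V,\ t\pt P)$.

If $Z$ is a rotation, let $K$ be $\chi$ times that rotation field, and put $(V^Z,P^Z)=(\ell_KV,\ell'_KP)$. If $Z=S$, let $K=\chi x$, and let $(V^Z,P^Z)$ be the sum of the two pairs above. In either case,
$$V^Z=\tilde ZV+M_1V,\qquad P^Z=\tilde ZP+M_2P .$$
Here $\tilde Z-Z$ is a time-independent spatial vector field with bounded support. The matrices $M_1(x)$ and $M_2(x)$ are smooth, and they equal the same constant matrix for large $|x|$. Therefore
$$P^Z-A_0V^Z=\big(\tilde ZA_0+M_2A_0-A_0M_1\big)V+\tilde ZG+M_2G .$$
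By \eqref{A1}, the matrix in parentheses is $O(\jx^{-4})$, together with all its derivatives. We apply Lemma \ref{LE} to $(V^Z,P^Z)$, noting that $s-4\le-s$ and $s+1\le2$. Since $\|ZV-V^Z\|_{LE_k}\les\|V\|_{LE_{k+1}}$, the lemma follows.
\end{proof}

\section{Global existence for charged conductors}\label{sec4}

We now prove Theorem \ref{main}, with
$$m=1000,\qquad N=2m-6 .$$
There are two levels of regularity. At the order $N$ we estimate the energy by time derivatives and the div-curl system, as in \cite{LPS}. At the order $m$ we control the vector fields, and the scaling field provides local decay in time, as in \cite{KSS04,MS05}. The derivatives lost in Section \ref{sec3} are regained by interpolation between the two levels.

{\em Local solutions:}
We use the following consequence of the local theory of Spitz \cite{Sp}. Compatible data in $H^\infty(\Ext)$, with values in a compact subset of our state ball, generate a unique maximal solution in $C^\infty([0,T_*);H^\infty(\Ext))$. If $T_*<\infty$, then either $U$ leaves every compact subset of the ball or $\|\nabla U(t)\|_{L^\infty}$ is unbounded.

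Put $V=U-U_q$, $P=\Theta(U)-\Theta(U_q)$ and $A=\Theta'(U)$. Then
\begin{equation}\label{eqV}
A\,\pt V=\pt P=\LL V .
\end{equation}
By finite speed of propagation for this symmetric hyperbolic system, $V$ has bounded support on each $[0,T]$ with $T<T_*$. The field $P(0)$ is neutral, since the data are compatible and $P(0)$ has bounded support. Thus $(V,P)$ is a Maxwell pair.

Let $\NN=P-A_0V$. By Taylor's formula and $\Theta''(0)=0$, each component of $\NN$ is a sum of terms $c(U_q,V)\,y\,V_iV_j$, where $c$ is smooth and $y$ is a component of $U_q$ or of $V$. By Lemma \ref{static}, $|U_q|_k+|ZU_q|_k\les\jx^{-2}$ for $Z\in\{\Omega,S\}$. Hence, as long as $|V|_{m+3}\les1$, the chain rule gives
\begin{align}
|\NN|_N&\les\big(\jx^{-2}+|V|_{m-3}\big)|V|_{m-3}|V|_N,\label{N1}\\
|Z\NN|_{m+3}&\les\big(\jx^{-2}+|V|_{m+3}\big)|V|_{m+3}\big(|ZV|_{m+3}+|V|_{m+3}\big).\label{N2}
\end{align}
In \eqref{N1} we used that at most one factor carries more than $N/2=m-3$ derivatives.

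Differentiating \eqref{eqV} in time, we find for $k\le N$
$$A\,\pt^{k+1}V-\LL\pt^kV=-\sum_{j=1}^k\binom kj(\pt^jA)\,\pt^{k+1-j}V .$$
The right side and $(\pt A)\pt^kV$ are sums of terms $\Theta^{(p)}(U)[\pt^{j_1}V,\dots,\pt^{j_p}V]$ with $p\ge2$. In each term, one index is at most $N$, and all the others lie in $[1,m-3]$. Since $|\Theta''(U)|\les\jx^{-2}+|V|$, these terms are $O(\Lambda(t)|V|_N)$, where
$$\Lambda(t)=\big\|\big(\jx^{-2}+|V|_{m-3}\big)|\pt V|_{m-3}\big\|_{L^\infty(\Ext)} .$$
The tangential part of $\pt^ke$ vanishes on $\pa\Ext$. Therefore, for $\sigma\in\{0,2\}$,
\begin{equation}\label{en}
\frac d{dt}\sum_{k\le N}\int\jx^{2\sigma}A\,\pt^kV\cdot\pt^kV\les\big(\sigma+\Lambda(t)\big)\|\jx^\sigma|V|_N\|_{L^2}^2 .
\end{equation}

The equation \eqref{eqV} gives $\|\jx^2|V|_N(0)\|_{L^2}\les\ep$. As long as $\|\jx^2|V|_N\|_{L^2}$ is small, \eqref{ell2} and \eqref{N1} show that its square is comparable to the sum in \eqref{en} with $\sigma=2$, and $\Lambda\les1$. By Gronwall's inequality and continuity, $T_*>1$ and
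\begin{equation}\label{start}
\|\jx^2|V|_N\|_{L^\infty_1L^2}\les\ep .
\end{equation}

{\em The bootstrap:}
For $1\le T<T_*$, let
$$\Aa(T)=\||V|_N\|_{L^\infty_TL^2}+\|V\|_{LE_{N-3}}+\|\Omega V\|_{LE_m}+\|SV\|_{LE_m}.$$
This is a continuous function of $T$, and $\Aa(1)\les\ep$ by \eqref{start}. We will prove that
\begin{equation}\label{boot}
\Aa\les\ep+\Aa^{3/2}\qquad\text{whenever }\Aa\le1 .
\end{equation}
Note that $|V|_{N-2}\les\Aa$ by Sobolev's inequality, so \eqref{N1} and \eqref{N2} are available.

{\em Decay at the lower level:}
Lemma \ref{sob}, with $\sigma=0$ and $\sigma=-s$, gives
\begin{equation}\label{d1}
\|\jx^{2/3}|V|_{m-2}\|_{L^\infty_TL^\infty}+\||V|_{m-2}\|_{L^2_TL^\infty}\les\Aa .
\end{equation}
From $t\pt=S-x\cdot\nabla$ we get $\jt|\pt V|_{m-1}\les|SV|_{m-1}+\jx|V|_m$. The first estimate of Lemma \ref{sob} then gives
\begin{equation}\label{d2}
\|\jt\jx^{-2}|\pt V|_{m-3}\|_{L^2_TL^\infty}\les\Aa .
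\end{equation}
Since $\jt^{-1}\in L^2$, \eqref{d1} and \eqref{d2} imply
\begin{equation}\label{d3}
\int_0^T\Lambda(t)\,dt\les\Aa .
\end{equation}
For $t\ge1$ and any function $v$ of time,
$$|v(t)|\le\frac2t\int_{t/2}^t|v|+\int_{t/2}^t|v'|\les t^{-1/2}\big(\|v\|_{L^2(0,t)}+\|\tau v'(\tau)\|_{L^2(0,t)}\big).$$
We apply this to $\pa^aV(\cdot,x)$ with $|a|\le m-3$. By \eqref{d1} and \eqref{d2},
\begin{equation}\label{d4}
|V|_{m-3}\les\Aa\min\big(\jx^{-2/3},\jx^2\jt^{-1/2}\big)\les\Aa\jx^{-16/25}\jt^{-1/200}.
\end{equation}
The last bound is the geometric mean with weights $99/100$ and $1/100$.

{\em Bounds at the upper level:}
By \eqref{en} with $\sigma=0$ and \eqref{d3},
$$\sum_{k\le N}\|\pt^kV\|_{L^\infty_TL^2}^2\les\ep^2+\Aa^3 .$$
By \eqref{N1}, $\||\NN|_N\|_{L^\infty_TL^2}\les\Aa^2$. So \eqref{ell2} yields
\begin{equation}\label{b1}
\||V|_N\|_{L^\infty_TL^2}\les\ep+\Aa^{3/2}.
\end{equation}
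Since $s<2/3$, \eqref{N1} and \eqref{d1} also give
\begin{equation}\label{NLE}
\|\jx^s|\NN|_N\|_{L^2_TL^2}\les\||V|_{m-3}\|_{L^2_TL^\infty}\||V|_N\|_{L^\infty_TL^2}\les\Aa^2 .
\end{equation}
By Lemma \ref{LE} and \eqref{start}, it follows that
\begin{equation}\label{b2}
\|V\|_{LE_{N-3}}\les\ep+\Aa^2 .
\end{equation}

{\em Bounds for the vector fields:}
Cover $[0,T]$ by unit intervals contained in it. Cover $\Ext$ by one set $\Ext\cap\{|x|<R\}$ and by unit balls contained in $\Ext$. Both coverings can be chosen with bounded overlap. On each product cell, $\jt$ and $\jx$ are comparable to constants, and the usual interpolation inequalities hold uniformly.

We first interpolate $C^{m+3}$ between $C^{m-3}$ and $C^{N-2}$. The exponent is $6/(m-5)<1/100$, so \eqref{d4} gives
\begin{equation}\label{i1}
|V|_{m+3}\les\Aa\jx^{-5/8}\jt^{-1/250}.
\end{equation}
Next we interpolate $H^{m+3}$ between $H^m$ and $H^{N-4}$. The exponent is $\theta=3/(m-10)<1/250$. We use $|ZV|_{N-4}\les\jt\jx|V|_{N-3}$, and sum over the cells by H\"older's inequality, to obtain
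\begin{equation}\label{i2}
\|\jx^{-s}(\jt\jx)^{-\theta}|ZV|_{m+3}\|_{L^2_TL^2}\les\|ZV\|_{LE_m}^{1-\theta}\|V\|_{LE_{N-3}}^\theta\les\Aa .
\end{equation}
Since $2s+\theta<5/4$ and $\theta<1/250$, \eqref{i1} shows that
$$\jx^{2s}(\jt\jx)^\theta\big(\jx^{-2}+|V|_{m+3}\big)|V|_{m+3}\les\Aa .$$
Together with \eqref{N2} and \eqref{i2}, this gives $\|\jx^s|Z\NN|_{m+3}\|_{L^2_TL^2}\les\Aa^2$. Lemma \ref{LEZ} with $k=m$, combined with \eqref{start}, \eqref{NLE} and \eqref{b2}, now yields
\begin{equation}\label{b3}
\|\Omega V\|_{LE_m}+\|SV\|_{LE_m}\les\ep+\Aa^2 .
\end{equation}

{\em Conclusion:}
Adding \eqref{b1}, \eqref{b2} and \eqref{b3} gives \eqref{boot}. If $\ep_0$ is small, continuity shows that $\Aa(T)\les\ep$ for all $T<T_*$. In particular $|V|_1\les\ep$, and the continuation criterion forces $T_*=\infty$. The bound \eqref{main1} is contained in $\Aa\les\ep$, and \eqref{main2} follows from \eqref{d4}. Theorem \ref{main} is proved.

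\section{Scattering}\label{sec5}

It remains to prove Theorem \ref{scat}. We regard $\chi P$ as a field on $\R^3$, and we let $\LL_0$ be the operator $\LL$ on $\R^3$. Then
$$(\pt-\LL_0)(\chi P)=\chi\LL(V-P)-[\LL,\chi]P=:F,\qquad V-P=(I-A_0)V-\NN .$$
By \eqref{A1}, \eqref{main1} and \eqref{NLE}, we have $\jx^sF\in L^2([0,\infty)\times\R^3)$.

Let $\Pi$ be the orthogonal projection onto divergence free fields in $L^2(\R^3)$. The components of $e^{t\LL_0}\Pi v$ solve the free wave equation. The free local energy estimate therefore gives
$$\|\jx^{-s}e^{t\LL_0}\Pi v\|_{L^2(\R^{1+3})}\les\|v\|_{L^2}.$$
By duality,
$$\Big\|\int_{t_1}^{t_2}e^{-t\LL_0}\Pi F(t)\,dt\Big\|_{L^2}\les\|\jx^sF\|_{L^2([t_1,t_2]\times\R^3)} .$$
Hence $e^{-t\LL_0}\Pi(\chi P)(t)$ converges in $L^2$ to some divergence free $v^+$. Put $V^+(t)=e^{t\LL_0}v^+$.

The gradient part of $\chi P$ is $\nabla\Delta^{-1}(\nabla\chi\cdot P)$. Its $L^2$ norm is bounded by a multiple of $\|\nabla\chi\cdot P\|_{L^{6/5}}$, which tends to zero by \eqref{main2}. Finally,
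$$|V-\chi P|\les\|V(t)\|_{L^\infty}\big(\jx^{-2}+|V|\big),$$
so $V-\chi P\to0$ in $L^2(\Ext)$ by \eqref{main1} and \eqref{main2}. Thus $V(t)-V^+(t)\to0$ in $L^2(\Ext)$, as claimed.

\end{document}
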